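# K-stability of moduli spaces of vector bundles of rank two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_C(r,d)$ be the moduli space of semistable bundles of rank $r$ with fixed determinant of degree $d$ on a curve $C$ of genus $g\ge2$. For $r\le3$, every $d$ and a general $C$, we prove that $M_C(r,d)$ is K-stable unless it is $\mathbb P^3$. We identify its K-moduli limits at maximally degenerate curves without separating nodes, in terms of bundles on orbifold curves. We also prove that $M_C(2,1)$ is K-stable for every curve of genus three.

## 1. Introduction

We work over $\mathbb C$. The space $M=M_C(r,d)$ is a Fano variety of Picard number one and dimension $(r^2-1)(g-1)$ [DN]. It is smooth when $(r,d)=1$.

A main use of its minimal rational curves has been to prove stability theorems. Mok and Sun [MS] used them for the Poincaré and Picard bundles. Hwang [Hw] proved that the tangent bundle of $M_C(2,1)$ is stable, and Wang and Wen [WW] recently did so for all ranks and degrees.

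The deeper question is whether $M$ carries a Kähler–Einstein metric. Xu and Zhuang [XZ, Problem 9] ask for a proof that $M_C(r,d)$ is K-stable, and for a modular description of its limits in the K-moduli space. To my knowledge, the previous results are the following (see [XZ, WW]).

* For $r=g=2$, the variety $M$ is $\mathbb P^3$ or a smooth intersection of two quadrics in $\mathbb P^5$. It is Kähler–Einstein [Na, AGP].
* Keller [Ke] proved that $M_C(2,1)$ is K-stable for a general curve $C$.

**Theorem A.** *Let $r\in\{2,3\}$, $g\ge2$, $(r,g)\ne(2,2)$ and $d\in\mathbb Z$. Then $M_C(r,d)$ is K-stable for all $C$ in a nonempty Zariski open subset of $M_g$.*

The new cases are rank three in all degrees and rank two in even degree. In particular, the smooth Fano manifold $M_C(3,1)$, of dimension $8(g-1)$, is Kähler–Einstein for general $C$ of any genus $g\ge2$.

To describe the limits, let $G$ be a connected trivalent graph of genus $g$ with no bridge. One example is a cycle of length $2g-2$ with every other edge doubled. Let $C_G$ be the stable curve with dual graph $G$, and let $\mathcal C_G$ be the balanced twisted curve with stabilizer $\mu_r$ at each node of $C_G$.

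Call a bundle on $\mathcal C_G$ *regular* if its fibre at each node is the regular representation of $\mu_r$. Fix a line bundle $\Lambda$ of degree $d$ whose fibres at the nodes are the determinant of that representation. Let $\mathfrak M_G$ be the smooth stack of regular bundles $E$ with an isomorphism $\det E\cong\Lambda$, and let $\omega$ be its canonical bundle. Put
$$X_G=\operatorname{Proj}\bigoplus_{m\ge0}H^0(\mathfrak M_G,\omega^{-m}).$$

**Theorem B.** *For $r,g,d$ as in Theorem A, $X_G$ is a K-polystable Fano variety, and $\operatorname{Aut}^0(X_G)$ is a torus of dimension $(r-1)(3g-3)$. It is the K-moduli limit of $M_C(r,d)$ along every one-parameter smoothing of $C_G$. Consequently, the rational map from $\overline M_g$ to the K-moduli space is regular at $[C_G]$.*

The last theorem needs no genericity assumption.

**Theorem C.** *For every smooth curve $C$ of genus three, the Fano sixfold $M_C(2,1)$ is K-stable.*

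These results do not settle the whole problem. I do not treat rank at least four, and Theorem C is the only result here that covers every curve of a given genus.

**Method.** Degenerations of $M$ indexed by trivalent graphs are due to Manon [Ma1, Ma2], and toric degenerations underlie Keller's theorem. Constructing the degeneration with twisted curves handles all degrees at once and makes it equivariant for $\operatorname{Pic}(C)[r]$. In rank three the limit is not toric: its torus action has complexity $2g-2$. A finite symmetry group reduces its K-polystability to a log canonical threshold estimate on $(\mathbb P^1)^{2g-2}$.

For Theorem C, the holomorphic Lefschetz formula forces a destabilizing centre to have codimension at most $g-1$. Hecke curves and the linear spaces of [MS] then exclude such a centre.

## 2. Results used

For a log Fano pair $(X,\Delta)$ put $L=-K_X-\Delta$. For a divisorial valuation $v$, let $A(v)$ be its log discrepancy, and set
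$$S(v)=\frac1{\operatorname{vol}L}\int_0^\infty\operatorname{vol}(L-tv)\,dt,\qquad \beta(v)=A(v)-S(v).$$
Let $s_1,\dots,s_N$ be a basis of $H^0(mL)$ compatible with the filtration by $v$. Then $S_m(v)=\frac1{mN}\sum v(s_i)$ tends to $S(v)$ as $m\to\infty$ through sufficiently divisible integers.

We use the following facts. A general reference is [Xu].

**(K1)** Let a torus $T$ act on a klt Fano variety $X$. Suppose $\beta(v)\ge0$ for all $T$-invariant divisorial $v$, with equality only if $v$ is trivial on $\mathbb C(X)^T$. Then $X$ is K-polystable [Zh]. (The valuations in the equality case come from one-parameter subgroups of $T$.)

**(K2)** If a finite group $\Gamma$ acts on $X$, then $X$ is K-polystable if and only if $X/\Gamma$, with its branch $\mathbb Q$-divisor, is K-polystable [LZ, Zh].

**(K3)** A log Fano pair is K-stable if and only if it is K-polystable and has finite automorphism group. K-stability is open in $\mathbb Q$-Gorenstein families [BlL, LXZ].

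**(K4)** If $(X,\Delta)$ is not K-stable, there is a divisor $F$ over $X$ with $\beta(F)\le0$ that induces a special test configuration. Such an $F$ is the only lc place of an lc pair $(X,\Delta+D)$, where $0\le D\sim_{\mathbb Q}tL$ and $t<1$ [Xu, Chapters 2 and 4].

We also use two facts about $M=M_C(r,d)$.

**(M1)** $H^0(M,-mK_M)$ is the space of sections of $\omega^{-m}$ on the stack of all bundles with the given determinant. Its dimension is that of the space of $\mathfrak{sl}_r$ conformal blocks of genus $g$ and level $k=2rm$, with one insertion of weight $k\varpi_d$ [DN, BL]. Here $d$ is read modulo $r$, and $\varpi_0=0$.

**(M2)** Unless $M=\mathbb P^3$, it has no nonzero vector fields, so $\operatorname{Aut}(M)$ is finite [NR, Hi].

## 3. An equivariant degeneration

In Sections 3–5, $r,g,d$ are as in Theorem A.

### 3.1. The three-pointed line

Let $\mathcal Y$ be the stack of rank $r$ bundles on $\mathbb P^1$ with trivialized determinant and complete flags at three points. A complete flag at $p$ is the same as a chain
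$$\cdots\subset E_{-1}\subset E_0=E\subset E_1\subset\cdots,\qquad E_{j+r}=E_j(p),$$
with quotients of length one. For $j\in\mathbb Z/r$, moving $E_j$ between its neighbours gives a map $\mathbb P^1\to\mathcal Y$. We call the degrees of a line bundle on these $3r$ lines its *labels*. They are its affine Dynkin labels.

By [LS], the labels identify $\operatorname{Pic}\mathcal Y$ with the lattice of triples of vectors in $\mathbb Z^{\mathbb Z/r}$ that have the same coordinate sum. This sum is the *level*. Spaces of sections are spaces of conformal blocks, and they vanish if some label is negative. All labels of $\omega_{\mathcal Y}^{-1}$ equal $2$.

Let $B=\bigoplus_\lambda B_\lambda$ be the Cox ring of $\mathcal Y$, and put
$$I=\{(a,b,c)\in(\mathbb Z/r)^3:a+b+c=0\}.$$
By Manon [Ma1, Ma2], $B$ is generated by elements $x_k$, $k\in I$, of level one. The labels of $x_{abc}$ are the unit vectors in positions $a,b,c$. For $r=2$ there are no relations. For $r=3$, after a change of signs, the only relation is
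$$y_0+y_1+y_2=0,\qquad y_j=\prod_{b-a=j}x_{abc}.$$
Thus $B$ is a normal domain and each $x_k$ is prime. All labels of $y_j$ equal $1$.

**Lemma 3.1.** *The degree map $\mathbb Z^I\to\operatorname{Pic}\mathcal Y$ has finite cokernel. For $r=2$ it is injective. For $r=3$ its kernel is generated by the exponent vectors of $y_1/y_0$ and $y_2/y_0$, and every nonzero graded piece has the form*
$$B_\lambda=x^{\alpha}\,\mathbb C[y_0,y_1]_n$$
*for a unique monomial $x^\alpha$ divisible by no $y_j$.*

*Proof.* View an exponent vector as a function on $I\cong\mathbb F_r^2$. Its labels are its sums along the lines in three of the $r+1$ directions. Suppose these sums vanish. By Fourier expansion, the function is zero if $r=2$. If $r=3$, it depends only on $b-a$ and has total sum zero. In both cases the image of the degree map has rank $3r-2$, which is the rank of $\operatorname{Pic}\mathcal Y$. The description of $B_\lambda$ follows from that of the kernel. ∎

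### 3.2. The ring of the limit

Let $V$ be the vertex set of $G$. Each $u\in V$ gives a component of $\mathcal C_G$, which is a projective line with three orbifold points $\tilde p$ of order $r$. Let $\pi$ be its coarse moduli map.

The chains $E_j=\pi_*E(j\tilde p)$ identify regular bundles on this component with bundles on $\mathbb P^1$ carrying three complete flags [Bo]. If $\det E=\Lambda|_u$, then $\pi_*E$ has degree
$$d_u=\deg\Lambda|_u-3(r-1)/2.$$
Tensoring with $\mathcal O(\tilde p)$ raises this degree by one and shifts the chain at $p$. So tensoring with $\mathcal O(-d_u\tilde p)$, at one chosen point, identifies the stack of these bundles with $\mathcal Y$.

To glue at a node, one identifies the $r$ isotypic lines on the two sides, compatibly with determinants. Hence $\mathfrak M_G\to\mathcal Y^V$ is a torsor under
$$T=\prod_{\text{edges}}\Big\{(t_j)\in\mathbb G_m^{\mathbb Z/r}:\prod_jt_j=1\Big\}.$$
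In particular, $\mathfrak M_G$ is irreducible and $\omega$ is pulled back from $\mathcal Y^V$.

We compute the line bundles associated with this torsor, first before shifting. The isotypic lines are $Q_j=E_j/E_{j-1}$. The labels of $Q_j$ are $-1$ in position $j$ and $+1$ in position $j-1$. The tangent characters of the two branches are inverse to each other, so $Q_j$ is glued to $Q'_{-j}$. The bundles $Q_j\otimes (Q'_{-j})^{-1}$ therefore identify the characters of the edge torus with the pairs of level-zero label vectors satisfying $\lambda'(j)=\lambda(-1-j)$.

After shifting, the condition on the two half-edges $h,h'$ of an edge $e$ becomes
$$\lambda_{h'}(j)=\lambda_h(s_e-j), \tag{1}$$
where
$$\sum_es_e=\sum_ud_u-(3g-3)\equiv d\pmod r. \tag{2}$$
Call $\lambda\in\operatorname{Pic}(\mathcal Y)^V$ *matched* if (1) holds on every edge. Decomposing sections into $T$-weight spaces gives
$$R_m:=H^0(\mathfrak M_G,\omega^{-m})=\bigoplus_{\substack{\lambda\text{ matched}\\ \text{of level }2rm}}\ \bigotimes_{u\in V}B_{\lambda_u}. \tag{3}$$
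The $T$-weight of a summand is obtained by subtracting $2m$ from every label.

So $R=\bigoplus R_m$ is the ring of invariants of a diagonalizable group acting on $B^{\otimes V}$. It is therefore a finitely generated normal domain.

**Lemma 3.2.** $\dim R_m=h^0(M_C(r,d),-mK)$.

*Proof.* Put $k=2rm$. Duality acts on labels by $j\mapsto-j$, and fusion with the simple current $k\varpi_s$ rotates them by $s$. By the factorization theorem [TUY], (3) therefore has the dimension of the space of genus $g$ conformal blocks with insertions $k\varpi_{s_e}$, one for each edge. By (2), these insertions fuse to $k\varpi_d$. Now apply (M1). ∎

### 3.3. The family

**Proposition 3.3.** *Take any smoothing of $C_G$ over $\mathbb C[[t]]$. After a finite base change, there is a flat projective family $\mathcal X\to\operatorname{Spec}\mathbb C[[t]]$ with the following properties.*

1. *Its geometric generic fibre is $M_C(r,d)$, where $C$ is the geometric generic curve. Its special fibre is $X_G$.*
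2. *$-K_{\mathcal X}\sim_{\mathbb Q}\mathcal O(1)$. In particular, $-K_{X_G}\sim_{\mathbb Q}\mathcal O(1)$.*
3. *The group $\Gamma=\operatorname{Pic}(C)[r]$ acts on $\mathcal X$ over the base. On $X_G$ it normalizes the action of $T$, and $\operatorname{Lie}(T)^\Gamma=0$.*

*Proof.* After taking an $r$-th root of $t$, the smoothing is the coarse space of a twisted curve $\mathcal C$ with special fibre $\mathcal C_G$ [Ch]. Coherent $H^2$ vanishes on $\mathcal C_G$. So $\Lambda$ extends to $\mathcal C$, and the stack of bundles with this determinant is smooth over $\mathbb C[[t]]$. Delete the non-regular components of its special fibre, and call the result $\mathfrak M$. It is irreducible, with irreducible special fibre $\mathfrak M_G$.

Put $\mathcal R_m=H^0(\mathfrak M,\omega^{-m})$. A nonzero section on the generic fibre has a finite order along the prime divisor $\mathfrak M_G=\{t=0\}$. Hence $\mathcal R_m$ is $t$-adically separated, and $\mathcal R_m[1/t]$ is the space of sections on the generic fibre. Moreover, $\mathcal R_m/t\mathcal R_m$ injects into $R_m$.

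It follows that $\mathcal R_m$ is finite and free, of rank $h^0(M_C(r,d),-mK)$. By Lemma 3.2, $\mathcal R_m/t\mathcal R_m=R_m$. By Nakayama's lemma, lifts of generators of $R$ generate $\mathcal R=\bigoplus\mathcal R_m$. So $\mathcal X=\operatorname{Proj}\mathcal R$ has property 1.

The fibres are normal, so $\mathcal X$ is normal. The equivalence in property 2 holds on the generic fibre. It extends to $\mathcal X$ because the only vertical prime divisor is principal, and it restricts to $X_G$ by adjunction.

The group scheme $\operatorname{Pic}(\mathcal C)[r]$ is finite étale of degree $r^{2g}$. Taking characters at the nodes gives a surjection $\Gamma\to H_1(G,\mathbb Z/r)$ [Ch]. Tensoring with a line bundle preserves regularity, so $\Gamma$ acts on $\mathcal R$.

An element with image $c\in H_1(G,\mathbb Z/r)$ rotates the isotypic lines at the node $e$ by $c_e$. It therefore acts on the corresponding factor of $T$ by the same rotation. Since $G$ has no bridge, every edge lies on a cycle, so every rotation occurs on that factor. A vector with coordinate sum zero that is fixed by all rotations is zero. This proves property 3. ∎

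## 4. The limit is K-polystable

Write $X=X_G$. Denote the generators of $B^{\otimes V}$ by $x_{u,k}$.

### 4.1. Symmetries and coordinates

An element $c$ of $H=H_1(G,\mathbb Z/r)$ is a function on half-edges. It takes opposite values on the two halves of an edge and has sum zero at each vertex. So it determines an element $c_u\in I$ for each $u$.

The substitution
$$x_{u,k}\mapsto x_{u,k+c_u}$$
preserves the matching condition (1). For $r=3$ it permutes $y_{u,0},y_{u,1},y_{u,2}$ cyclically. Thus $H$ acts on $R$.

The graph $G$ has no loops, and $G\setminus\{u\}$ is connected, since otherwise some edge at $u$ would be a bridge. Hence any two edges at $u$ lie on a cycle, and $H\to I$, $c\mapsto c_u$, is surjective. That is,
$$H\text{ permutes the variables at each vertex transitively.} \tag{4}$$

Put
$$\sigma=\prod_{u,k}x_{u,k}^2\in R_r,\qquad X^\circ=\{\sigma\ne0\}.$$
Let $\mathbb M$ be the lattice of Laurent monomials in the $x_{u,k}$ whose degree is matched of level zero. These monomials span $\mathcal O(X^\circ)$. Those of degree zero form a direct summand of $\mathbb M$. Let $\chi_1,\dots,\chi_\ell$ be a basis of a complement.

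For $r=3$, let $Q=(\mathbb P^1)^V$, with coordinates $z_u=y_{u,1}/y_{u,0}$. Let $\Delta$ be the divisor $\sum_u\{y_{u,0}y_{u,1}y_{u,2}=0\}$ on $Q$. For $r=2$, let $Q$ be a point and $\Delta=0$. Lemma 3.1 gives
$$X^\circ\cong(Q\setminus\Delta)\times\mathbb G_m^\ell,\qquad \mathcal O(X^\circ)^*/\mathbb C^*=\mathbb M.$$
The torus $T$ acts through an isogeny onto $\mathbb G_m^\ell$. In particular $\mathbb C(X)^T=\mathbb C(Q)$.

Let $(P,\partial P)$ be $(\mathbb P^1)^\ell$ with its toric boundary, and put $D_*=\frac1r\operatorname{div}\sigma$.

**Lemma 4.1.** *The pair $(X,D_*)$ is crepant birational to $(Q,\tfrac23\Delta)\times(P,\partial P)$.*

*Proof.* Consider the form
$$\Omega=\bigwedge_u\frac{dz_u}{\big(z_u(1+z_u)\big)^{2/3}}\wedge\bigwedge_i\frac{d\chi_i}{\chi_i},$$
omitting the first factor if $r=2$. Its cube is single-valued, and its divisor on $Q\times P$ is $-\frac23\Delta-\partial P$. It has no zeros or poles on $X^\circ$, and $H$ preserves it up to scalars.

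By Proposition 3.3, $\operatorname{div}_X\Omega+D_*\sim_{\mathbb Q}0$. A multiple of this divisor is therefore the divisor of a unit on $X^\circ$, and the class of that unit in $\mathbb M$ is $H$-invariant. By (4), its exponents at each vertex are all equal. Its level is zero, so they vanish. Hence $\operatorname{div}_X\Omega=-D_*$. ∎

### 4.2. The main estimate

**Proposition 4.2.** *There is $\varepsilon>0$ with the following property. Let $v$ be a $T$-invariant divisorial valuation over $X$, and let $\bar v$ be its restriction to $\mathbb C(Q)$. Then*
$$A_X(v)-S(v)\ge\varepsilon A_Q(\bar v).$$
*Consequently, $X$ is klt and K-polystable.*

*Proof.* The valuation $\bar v$ is trivial or divisorial. For any $\mathbb Q$-divisor $\bar D$ on $Q$,
$$A_{(Q,\bar D)\times(P,\partial P)}(v)\ge A_{Q,\bar D}(\bar v). \tag{5}$$
If $\bar v$ is trivial, this holds because $(P,\partial P)$ is lc. Otherwise, pass to a smooth model of $Q$ on which the centre of $\bar v$ is a divisor $F$. The inequality then holds because $F+\partial P$ has simple normal crossings over the generic point of $F$.

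Fix a sufficiently divisible $m$ and put $N=\dim R_m$. The filtration by $v$ respects the decomposition (3).

*Rank two.* The monomials form a basis of $R_m$ compatible with $v$. Their product is $H$-invariant, so by (4) its divisor is $mND_*$. Lemma 4.1 and (5) give $A_X(v)-S_m(v)=A_{X,D_*}(v)\ge0$, as required.

*Rank three.* By Lemma 3.1, each nonzero summand of (3) has the form
$$x^{\alpha(\lambda)}\,H^0\big(Q,\mathcal O((n_u(\lambda))_{u\in V})\big).$$
Choose a closed point $p$ in the centre of $\bar v$, and affine coordinates on the factors of $Q$ vanishing at $p$. Filter each space $H^0(Q,\mathcal O(n(\lambda)))$ by the lexicographically smallest monomial at $p$.

Any two filtrations of a vector space have a common compatible basis. Choose such a basis of each summand for this filtration and the one given by $v$. Its lowest exponents fill the box $\prod_u\{0,\dots,n_u(\lambda)\}$, so their average is $(n_u(\lambda)/2)_u$.

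Now average over all $N$ basis elements. Let $\bar n_u$ be the average of $n_u(\lambda)/m$, and let $f_u$ be the average of $\alpha_{u,k}(\lambda)/m$. By (4), $f_u$ does not depend on $k$. Comparing levels gives $9f_u+3\bar n_u=6$, that is,
$$3f_u+\bar n_u=2. \tag{6}$$
The product of all the basis elements is
$$\Phi=\prod_u(y_{u,0}y_{u,1}y_{u,2})^{mNf_u}\cdot\Phi'.$$
Here $\Phi'$ is a form on $Q$ of multidegree $(mN\bar n_u)_u$, with lowest exponent $(mN\bar n_u/2)_u$ at $p$. So $\Phi$ is itself a form on $Q$. Put
$$D=\tfrac1{mN}\operatorname{div}_X\Phi,\qquad \bar D=\tfrac1{mN}\operatorname{div}_Q\Phi.$$

At most one of the three linear forms $y_{u,j}$ vanishes at $p$. By (6), the $u$-th lowest exponent of $\Phi$, divided by $mN$, is therefore at most
$$f_u+\frac{\bar n_u}2=1-\frac{f_u}2.$$
By semicontinuity, the log canonical threshold of a polynomial is at least that of its lowest monomial. With $f=\min_uf_u$, we obtain
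$$\bar v(\bar D)\le(1-f/2)\,A_Q(\bar v).$$

The quotient $\Phi^3/\sigma^{mN}$ is a rational function on $Q$. So Lemma 4.1 shows that $(X,D)$ is crepant birational to $(Q,\bar D)\times(P,\partial P)$. By (5),
$$A_X(v)-S_m(v)=A_{X,D}(v)\ge A_{Q,\bar D}(\bar v)\ge\frac f2A_Q(\bar v). \tag{7}$$

The number $f$ depends on $m$ but not on $v$. We show that it stays away from zero. Let $h$ be a half-edge at $u$. Since all labels of the $y_j$ are equal,
$$\sum_k\alpha_{u,k}(\lambda)\ge|\lambda_h(0)-\lambda_h(1)|.$$
The right side is the absolute value of a nonzero linear form in the $T$-weight. As $m\to\infty$, the distribution of the weights divided by $m$ converges to the Duistermaat–Heckman measure. This measure is absolutely continuous, because $T$ acts with finite kernel. Hence $\liminf_mf_u>0$. Letting $m\to\infty$ in (7) proves the inequality.

In both ranks, $A_X(v)\ge S(v)>0$ for every invariant divisorial $v$. Applying this on an equivariant resolution shows that $X$ is klt. If $\beta(v)=0$, then $\bar v$ is trivial. So $X$ is K-polystable by (K1). ∎

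### 4.3. Automorphisms

**Proposition 4.3.** *$\operatorname{Aut}^0(X)$ is the image of $T$.*

*Proof.* **Step 1. Each variable defines its own prime divisor.** Fix $(u,k)$. We construct a monomial in $R$ that involves every variable except $x_{u,k}$.

Start with the exponent vector $k'\mapsto1-r^2\delta_{k,k'}$ at $u$. Its labels on a half-edge $h$ at $u$ are $j\mapsto r-r^2\delta_{j,k_h}$. For each edge $e=\{h,h'\}$ from $u$ to a vertex $u'$, add at $u'$ the function
$$k'\mapsto1-r\,\delta_{k'_{h'},\,s_e-k_h}.$$
This function has the matching labels on $h'$, and zero labels on the other two half-edges at $u'$. We obtain an element $w\in\mathbb M$.

The exponent of $x_{u,k}$ in $w$ is $1-r^2$, and every other exponent is strictly larger. For $r=3$ the others are at least $-6$. For $r=2$ they are at least $-2$, because $g\ge3$ excludes a triple edge. So $w^2\sigma^{r^2-1}$ is the required monomial.

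The prime ideals $R\cap(x_{u,k})$ are therefore pairwise incomparable. Their intersection is the radical of $\sigma R$. So they are the minimal primes of $\sigma$, and they define distinct prime divisors $D_{u,k}$ whose union is $X\setminus X^\circ$. On $\mathbb C(X)$, the valuation $\operatorname{ord}_{x_{u,k}}$ is a positive multiple of $\operatorname{ord}_{D_{u,k}}$.

**Step 2. These divisors are rigid.** Let $\varphi\in H^0(X,D_{u,k})$ be a $T$-eigenfunction. By Step 1 and normality, $\varphi=\Psi/x_{u,k}^b$ for some $b\ge0$ and some homogeneous $\Psi\in B^{\otimes V}$.

At every vertex other than $u$, the element $\Psi$ has level zero, so all its labels there vanish. The degree of $\varphi$ is matched and $G$ has no loops, so the labels of $\varphi$ at $u$ vanish too. Thus $\Psi$ has the same degree as $x_{u,k}^b$. By Lemma 3.1, $\varphi$ is constant. Hence $h^0(X,D_{u,k})=1$.

**Step 3.** The connected linear group $\operatorname{Aut}^0(X)$ preserves divisor classes. By Step 2 it preserves each $D_{u,k}$, and hence $X^\circ$. It therefore multiplies each unit of $X^\circ$ by a scalar. Since both $z_u$ and $1+z_u$ are units, it fixes $z_u$. So it acts by rescaling the $\chi_i$, that is, through $T$. ∎

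## 5. Proofs of Theorems A and B

Let $\mathcal X$ be as in Proposition 3.3, and replace $\Gamma$ by its image in $\operatorname{Aut}(\mathcal X)$. This group acts faithfully on $X=X_G$. Indeed, an element of finite order that acts by a scalar on $R_m$ also does so on $\mathcal R_m$.

Taking invariants commutes with restriction to fibres. So $\mathcal X/\Gamma$, with its branch divisor, is a $\mathbb Q$-Gorenstein family of log Fano pairs. By adjunction, its special fibre is $X/\Gamma$ with its branch divisor.

This special fibre is K-polystable by Proposition 4.2 and (K2). A vector field on it that is tangent to the branch divisor lifts to a $\Gamma$-invariant vector field on $X$. By Propositions 4.3 and 3.3, the space of such fields is $\operatorname{Lie}(T)^\Gamma=0$. So the special fibre is K-stable.

Spread the family out over a smooth variety and apply (K3). It follows that the geometric generic fibre of $\mathcal X/\Gamma$ is K-stable as a pair. By (K2), the geometric generic fibre $M_C(r,d)$ of $\mathcal X$ is K-polystable, and by (M2) it is K-stable. The K-stable locus in $M_g$ is open by (K3), and we have shown that it is nonempty. This proves Theorem A.

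Propositions 3.3, 4.2 and 4.3 give all of Theorem B except its last sentence. For that, consider the closure of the graph of the rational map. Every point of its fibre over $[C_G]$ is a limit along a smoothing of $C_G$. The K-moduli space is proper and separated [LXZ], so this fibre is the single point $[X_G]$. Since $\overline M_g$ is normal, Zariski's main theorem shows that the map is regular at $[C_G]$. ∎

## 6. Every curve of genus three

In this section $M=M_C(2,1)$ and $\Gamma=\operatorname{Pic}(C)[2]$. Let $\Theta$ be the ample generator of $\operatorname{Pic}M$, so that $L=-K_M=2\Theta$.

### 6.1. Destabilizing centres are large

The results of this subsection hold for every curve of genus $g\ge2$.

**Lemma 6.1.** *The stabilizer in $\Gamma$ of a point of $M$ has order at most four. If it is generated by independent elements $a,b$, then $a\cup b\ne0$ in $H^2(C,\mathbb Z/2)$.*

*Proof.* If $E\cong E\otimes a$, then $a$ is a direct summand of the polystable rank four bundle $\operatorname{End}E$. This gives the bound. In the case of equality, $\operatorname{End}_0E=a\oplus b\oplus(a\otimes b)$, and this decomposition is orthogonal for the trace form. Therefore $a\cup b=w_2(\operatorname{End}_0E)=\deg E\bmod2$. ∎

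**Proposition 6.2.** *If $M$ is not K-stable, there is a divisor $F$ over $M$ with $\beta(F)\le0$ whose centre $Z$ is $\Gamma$-invariant and satisfies*
$$2\le\operatorname{codim}Z\le g-1.$$

The divisibility argument below is in the spirit of the bounds for abelian group actions in [KZ].

*Proof.* By (K2), (K3) and (M2), the quotient $M/\Gamma$ is not K-stable. Apply (K4) to it and pull the resulting pair back to $M$. We get an lc pair $(M,D)$ with $-(K_M+D)$ ample and with only finitely many lc places.

On a log resolution these places are disjoint divisors, since two that met would produce infinitely many others. Their union is connected by the Kollár–Shokurov theorem. So there is exactly one place $F$. It is $\Gamma$-invariant. It satisfies $\beta(F)\le0$, because $A$ and $S$ are both multiplied by the ramification index.

The centre $Z$ of $F$ is a minimal lc centre, so it has rational singularities. Its ideal is the multiplier ideal of $D$, so Nadel vanishing gives $H^i(\mathcal O_Z)=0$ for $i>0$. The same vanishing holds on a $\Gamma$-equivariant resolution $\tilde Z$.

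Fix $0\ne a\in\Gamma$ and write $a^\perp=\langle a\rangle\oplus\Gamma'$. Then $|\Gamma'|=2^{2g-2}$. By Lemma 6.1, $\Gamma'$ acts freely on the fixed locus $W=\tilde Z^a$. The normal bundle of $W$ descends to $W'=W/\Gamma'$; let $\xi_i$ be its Chern roots. The holomorphic Lefschetz formula gives
$$1=2^{2g-2}\int_{W'}\frac{\operatorname{td}(W')}{\prod_i(1+e^{-\xi_i})}.$$

On a component of codimension $c$, put $\eta_i=e^{-\xi_i}-1$. Then
$$\prod_i(2+\eta_i)^{-1}=\sum_{j=0}^{\dim Z-c}(-1)^j2^{-c-j}h_j(\eta),$$
where $h_j$ is the complete symmetric polynomial. Each $h_j(\eta)$ is the Chern character of an integral K-theory class. By Riemann–Roch, the integral lies in $2^{-\dim Z}\mathbb Z$. Hence $\dim Z\ge2g-2$, that is, $\operatorname{codim}Z\le g-1$.

Finally, a prime divisor in $|k\Theta|$ has $A=1$ and $S=2/(k(3g-2))<1$. So $Z$ is not a divisor. ∎

For the rest of the paper let $g=3$. Suppose that $M$ is not K-stable, and take $F$ and $Z$ as in Proposition 6.2. Then $Z$ has codimension two.

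### 6.2. Two estimates from Hecke modifications

**Lemma 6.3.** *If $0\le D\sim_{\mathbb Q}\lambda L$, then $\operatorname{ord}_F(D)\le4\lambda A(F)$.*

*Proof.* On a smooth variety, $\operatorname{ord}_F(D)\le A(F)\operatorname{mult}_ZD$. So it suffices to show that a nonzero section $s\in H^0(mL)$ has multiplicity at most $4m$ along $Z$.

Let $E$ be a general point of $Z$. A point $x\in C$ and a nonzero nilpotent $\xi\in\operatorname{End}(E_x)$ determine a Hecke curve through $E$ in the stack of bundles. It has anticanonical degree four. Its tangent vector at $E$ is the functional $\phi\mapsto\operatorname{tr}(\xi\phi(x))$ on $H^0(K_C\otimes\operatorname{End}_0E)$; see [Hw].

These vectors form an irreducible cone that spans $T_EM$. The image of the cone in the two-dimensional normal space to $Z$ is therefore dense. So the leading term of $s$ along $Z$ is nonzero on some Hecke tangent vector.

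By (M1), $s$ extends to the stack. Its restriction to that Hecke curve is a nonzero section of $\mathcal O(4m)$ vanishing to order $\operatorname{mult}_Zs$ at $E$. ∎

**Lemma 6.4.** $\Theta^4\cdot Z\ge64$.

*Proof.* Let $\mathcal E$ be a universal bundle, and put $\kappa=c_1(\mathcal E_x)^2-4c_2(\mathcal E_x)$. By [Ne, Th]:

* $H^4(M,\mathbb Q)$ has basis $\Theta^2,\kappa$;
* $2\Theta$ is the integral of $c_2(\operatorname{End}\mathcal E)$ along $C$;
* $\Theta^6=224$ and $\Theta^4\kappa=-64$.

Write $[Z]=a\Theta^2+b\kappa$, so that $\Theta^4\cdot Z=224a-64b$. We intersect $Z$ with three kinds of surfaces.

(i) Let $\Lambda$ be the fixed determinant, of degree one. The nonsplit extensions of $\Lambda$ by $\mathcal O_C$ are stable and form a plane, as in [MS]. On this plane $\Theta=h$ and $\kappa=h^2$, where $h$ is the class of a line. Hence $a+b\in\mathbb Z$.

(ii) The Hecke modifications of a general bundle at two fixed distinct points form a surface $\mathbb P^1\times\mathbb P^1$. On it $\Theta=\mathcal O(2,2)$ and $\kappa=0$. Its intersection number with $Z$ is $8a$.

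(iii) The Hecke modifications of a general bundle $E'$ of degree zero at one moving point form the ruled surface $\mathbb P(E')$. Let $h$ be its tautological class and $f$ a fibre, so that $h^2=0$ and $hf=1$. Let $\delta\subset\mathbb P(E')\times C$ be the graph of the projection. The family is the kernel of $E'\to\mathcal O_\delta(h)$, and its endomorphism bundle has $c_2=4h\delta-\delta^2$. Thus $\Theta=2h+2f$, $\Theta^2=8$ and $\kappa=-4$. To fix the determinant, we pass to a finite étale cover of the base $C$ and twist by line bundles. The intersection number with $Z$ is then a positive multiple of $8a-4b$.

In (ii) and (iii), let the initial bundle vary. The total space then maps smoothly to the stack of bundles with determinant $\Lambda$, in which the unstable locus has codimension $g=3$. So a general surface in either family maps into $M$, and the preimage of $Z$ in it is finite. Therefore
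$$8a\in\mathbb Z_{\ge0},\qquad b\le2a.$$

Next we show that $16$ divides $\Theta^4\cdot Z$. The system $|\Theta|$ contains $\Gamma$-invariant divisors, namely the Pfaffian divisors of odd theta characteristics [Be]. So $\Theta$ is $\Gamma$-linearizable.

The intersection of $\Theta$ with an invariant cycle can then be represented by an invariant cycle. To see this, choose one component in each orbit. On it, take a rational section of $\Theta$ that is an eigenvector for the stabilizer, and translate its divisor. Thus $\Theta^4\cdot Z$ is the degree of an invariant zero-cycle. By Lemma 6.1, every orbit has size divisible by $16$.

Since $\Theta^4\cdot Z=288a-64(a+b)$, we get $18a\in\mathbb Z$. Together with $8a\in\mathbb Z$, this gives $2a\in\mathbb Z$. There are three cases.

* If $a=0$, the degree is a positive multiple of $64$.
* If $a=\frac12$, then $b\le\frac12$, and the degree is at least $80$.
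* If $a\ge1$, the degree is at least $96a$. ∎

### 6.3. Proof of Theorem C

Put $A=A(F)$. We bound $\operatorname{vol}(L-xAF)$. By Lemma 6.3 it vanishes for $x>4$, so let $0\le x\le4$.

Consider the sections of $mL$ that vanish to order at least $mxA$ along $F$, and assume there is a nonzero one. The fixed divisor of this linear system is $\mathbb Q$-linearly equivalent to $\lambda mL$ for some $\lambda\in[0,1]$. Let $\mathfrak b$ be the base ideal of the moving part. By Lemma 6.3,
$$\operatorname{ord}_F\mathfrak b\ge mAy,\qquad\text{where } y=\max(x-4\lambda,0).$$
In the two-dimensional local ring $\mathcal O_{M,Z}$, we have $e(\mathfrak b)\ge4/\operatorname{lct}(\mathfrak b)^2$ by [dFEM]. Hence $e(\mathfrak b)\ge4m^2y^2$.

Let $mN$ be the free part of the linear system on a resolution. Two general moving members meet along $Z$ with multiplicity $e(\mathfrak b)$. By Lemma 6.4,
$$\frac{N^2\cdot L^4}{L^6}\le(1-\lambda)^2-4y^2\,\frac{L^4\cdot Z}{L^6}
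=(1-\lambda)^2-y^2\,\frac{\Theta^4\cdot Z}{224}\le(1-\lambda)^2-\frac27y^2.$$

We have $4(1-\lambda)\le(4-x)+y$ and $\frac{25}2+\frac72=16$. So the Cauchy–Schwarz inequality gives
$$(1-\lambda)^2\le\frac2{25}(4-x)^2+\frac27y^2.$$
Combining these with the Khovanskii–Teissier inequality, we obtain
$$\frac{N^6}{L^6}\le\Big(\frac{N^2\cdot L^4}{L^6}\Big)^3\le\Big(\frac{4-x}{\rho}\Big)^6,\qquad\rho=\frac5{\sqrt2}.$$

By Fujita approximation, the same bound holds for $\operatorname{vol}(L-xAF)/L^6$. This ratio is also at most $1$. Therefore
$$\frac{S(F)}{A}\le\int_0^4\min\Big\{1,\Big(\frac{4-x}\rho\Big)^6\Big\}\,dx=4-\frac{6\rho}7=4-\frac{15\sqrt2}7<1.$$
This contradicts $\beta(F)\le0$, and proves Theorem C. ∎
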